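\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\BIS}{\#\textsc{BIS}}
\newcommand{\Spin}[1]{\#\textsc{Ferro}$(#1)$}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Dir}{\mathcal{E}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\av}[1]{\langle #1\rangle}
\let\epsilon\varepsilon

\title{Symmetry, Monotonicity, and Approximation for Ferromagnets beyond Two Spins}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a fully polynomial-time randomized approximation scheme (FPRAS) for the partition function of the classical Heisenberg ferromagnet, on every graph and at every temperature. The same holds for the $O(N)$ model for all $N\le 4$. For the three-state Blume--Capel ferromagnet we find the exact threshold between an FPRAS and \BIS-hardness. Both algorithms reduce the model to a monotone system. The main new idea is that a continuous symmetry forces a monotone system to mix rapidly.
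\end{abstract}

\maketitle

\section{Introduction}

A spin system puts a spin on each vertex of a graph and lets neighbors interact. In this paper the spins are vectors. Fix a probability measure $\rho$ on the unit ball of $\RR^N$. An instance is a set $V$ of $n$ vertices with couplings $J_{ij}=J_{ji}\ge0$, where $J_{ii}=0$. For a configuration $s=(s_i)_{i\in V}$ put
\[
H(s)=\sum_{i<j}J_{ij}\,s_i\cdot s_j,\qquad Z_\rho(J)=\int e^{H(s)}\,\rho^{\otimes V}(ds).
\]
We call $Z_\rho(J)$ the partition function, and $e^{H}\rho^{\otimes V}/Z_\rho(J)$ the Gibbs measure. The system is ferromagnetic because the couplings are non-negative.

When $\rho$ is uniform on the unit sphere we get the \emph{$O(N)$ model}, and write $Z_N$ for $Z_\rho$. The cases $N=1,2,3$ are the Ising, XY and Heisenberg models. When $\rho$ is uniform on the vertices of a regular simplex we get the Potts model. When $\rho$ is the even measure on $\{-1,0,1\}$ with $\rho(\{\pm1\})=\kappa$, we get the \emph{Blume--Capel model} with density $\kappa$.

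For anti-ferromagnetic $2$-spin systems, approximating the partition function becomes hard where uniqueness on trees fails. Ferromagnets behave differently. Jerrum and Sinclair \cite{JS93} gave an FPRAS for the Ising model on all graphs and at all temperatures, with no regard to uniqueness. Much later work asks how far this extends. For asymmetric $2$-spin systems, algorithms are known up to certain values of the external field \cite{GJP03,GL18,GLL20,FGY26}. Guo and Lu \cite{GL18} identified a threshold that is tight up to an integrality gap for a range of interactions. For larger fields the problem is as hard as \BIS, the problem of counting independent sets in bipartite graphs \cite{GJ07,LLZ14}. No FPRAS is known for \BIS. The recent algorithm of Liu and Yin \cite{LY26} takes time $\exp(\widetilde O(n^{1/3}))$.

Beyond two spins, the best known result is negative: the Potts model with three or more states is \BIS-hard \cite{GJ12}. On the positive side, some models can be assembled from Ising spins \cite{Gri69} and so inherit an FPRAS. Bravyi and Gosset \cite{BG17} treated the quantum XY ferromagnet, whose large-spin limit is the case $N=2$. To our knowledge, no FPRAS on general graphs was known for the Heisenberg model, or for any $O(N)$ model with $N\ge3$.

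\subsection{Our Contribution}

We consider the following problem.
\begin{description}
\item[Name] \Spin{\rho}.
\item[Instance] A set $V$ of $n$ vertices and non-negative rational couplings $J$.
\item[Output] $Z_\rho(J)$.
\end{description}
Throughout, $B$ is a number with $B\ge\max\{1,\sum_{i<j}J_{ij}\}$. An FPRAS must achieve relative error $\epsilon$ with probability $3/4$, in time polynomial in $B$, $1/\epsilon$ and the input length. For a graph at a fixed temperature one has $B=O(n^2)$, so this is the usual notion.

Our main result extends the Jerrum--Sinclair theorem to continuous spins.

\begin{theorem}\label{thm:ON}
For each $N\le4$ there is an FPRAS for the ferromagnetic $O(N)$ model. Given real arithmetic, one can also sample from its Gibbs measure within total variation distance $\epsilon$, in time polynomial in $n$, $B$ and $1/\epsilon$.
\end{theorem}

No condition is placed on the degrees or the temperature. The theorem also covers external fields $\sum_i h_i\,s_i\cdot e$, where $e$ is a fixed unit vector and $h_i\ge0$. To see this, add a vertex coupled to each $i$ with strength $h_i$, and rotate its spin to $e$. So spins on a tetrahedron give a \BIS-hard problem, whereas spins on the sphere around it give a tractable one.

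Discrete spins do have a computational threshold. For the Blume--Capel model we locate it exactly, including the boundary case.

\begin{theorem}\label{thm:BC}
Fix a rational $\kappa\in(0,1)$. The ferromagnetic Blume--Capel model with density $\kappa$ has an FPRAS if $\kappa\ge1/3$, and is \BIS-hard to approximate if $\kappa<1/3$.
\end{theorem}

For $\kappa\ge1/2$ a Blume--Capel spin is the average of two coupled Ising spins, so \cite{JS93} applies. For $\kappa<1/2$ the Lee--Yang theorem fails already on one vertex. The value $1/3$ is the mean-field tricritical point \cite{BEG71}, where the phase transition turns from continuous to first order.

Both algorithms separate magnitudes from directions. Once the magnitudes are fixed, the directions form simpler ferromagnets, whose partition functions we can approximate. The magnitudes form a log-supermodular system. Such systems include \BIS, so monotonicity alone gives no FPRAS. What we add is a Poincar\'e inequality for increasing functions. For the $O(N)$ model it comes from slowly rotating all spins together, which costs no energy. For the Blume--Capel model it comes from a random walk expansion.

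Several ingredients are borrowed. Feng, Guo and Zhang \cite{FGZ26} introduced this kind of Poincar\'e inequality, and its use for mixing, for the Ising random-cluster model. Splitting a spin into two blocks of dimension at most two goes back to \cite{Dun76,KPV76}, and is related to Wolff's embedding \cite{Wol89}. The resulting monotonicity appears in \cite{Cha98,CC98}. The walk expansion is that of Brydges, Fr\"ohlich and Spencer \cite{BFS82}. Our hardness proof follows the strategy of \cite{GJ12}.

We do not settle \BIS, and we do not close the gap left in \cite{GL18} for two spins. For $N\ge5$ our result is conditional on Griffiths' second inequality (Section~\ref{sec:discussion}). We have made no attempt to optimize the running times.

\section{Preliminaries}

We write $\av{\cdot}$ for Gibbs expectations. Changing each coupling by at most $\eta$ changes $\log Z_\rho$ by at most $n^2\eta$. Hence inverse polynomial precision suffices for the real numbers in our counting algorithms, and we do not mention rounding again.

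\subsection{Correlation Inequalities}

Vectors are ordered coordinatewise, and ``increasing'' means non-decreasing. A function $A>0$ on a product of subsets of $\RR$ is \emph{log-supermodular} if $A(x)A(y)\le A(x\vee y)A(x\wedge y)$ for all $x,y$. For smooth $A$ on a box, this means $\partial_i\partial_j\log A\ge0$ for $i\ne j$.

\begin{proposition}[\cite{KR80}]\label{prop:KR}
Let all integrals be taken against a fixed product measure.
\begin{enumerate}
\item If $f_1,\dots,f_4\ge0$ satisfy $f_1(x)f_2(y)\le f_3(x\vee y)f_4(x\wedge y)$ for all $x,y$, then $\int f_1\int f_2\le\int f_3\int f_4$. In particular, integrating out coordinates preserves log-supermodularity.
\item (FKG) Under a log-supermodular density, any two increasing functions have non-negative covariance.
\end{enumerate}
\end{proposition}

Let $(\mathrm G_N)$ be the statement that, in every ferromagnetic $O(N)$ model,
\[
\av{s_i\cdot s_j}\ge0\quad\text{and}\quad\Cov(s_i\cdot s_j,\,s_k\cdot s_l)\ge0\qquad\text{for all }i,j,k,l.
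\]
These are Griffiths' inequalities. They hold for $N=1$ \cite{Gri67,KS68} and for $N=2$ \cite{Gin70}. For $t\in[0,\infty)^V$, let $J^t_{ij}=J_{ij}t_it_j$.

\begin{lemma}\label{lem:lsm}
If $(\mathrm G_N)$ holds, then $t\mapsto Z_N(J^t)$ is increasing and log-supermodular.
\end{lemma}
\begin{proof}
Let $E_i=\sum_lJ_{il}t_l\,s_i\cdot s_l$. Then $\partial_i\log Z_N(J^t)=\av{E_i}\ge0$. For $i\ne j$,
\[
\partial_i\partial_j\log Z_N(J^t)=J_{ij}\av{s_i\cdot s_j}+\Cov(E_i,E_j)\ge0.\qedhere
\]
\end{proof}

Section~\ref{sec:BC} also uses Wells' inequality (see \cite{BLP81}), whose proof we recall in Section~\ref{sec:missing}.

\begin{proposition}\label{prop:wells}
Let $\nu,\nu'$ be even probability measures on $[-1,1]$ such that
\begin{equation}\label{eqn:wells}
\iint(x+y)^p(x-y)^q\,\nu(dx)\,\nu'(dy)\ge0\qquad\text{for all integers }p,q\ge0.
\end{equation}
Consider a ferromagnet in which one vertex has spin measure $\nu$ and all others have Ising spins. Replacing $\nu$ by $\nu'$ does not increase $\av{s_is_j}$ for any $i\ne j$.
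\end{proposition}

\subsection{The Monotone Poincar\'e Inequality}\label{sec:poincare}

Partition the spin space into \emph{cells} $C_1,\dots,C_K$ of positive measure. For $k\in\{1,\dots,K\}^V$, define the \emph{cell weight}
\[
W(k)=\int_{\prod_iC_{k_i}}e^{H(s)}\,\rho^{\otimes V}(ds).
\]
These weights sum to $Z_\rho(J)$. Let $\pi=W/Z_\rho(J)$ be the law of the cell vector, and let $|k|=\sum_ik_i$. For a function $f$ of $k$, put
\[
\Dir_i(f)=\EE_\pi\big[\Cov\big(f,k_i\mid (k_j)_{j\ne i}\big)\big].
\]

\begin{definition}\label{def:poincare}
We say that $\pi$ has \emph{monotone Poincar\'e constant} $\tau\ge1$ if every increasing $f$ satisfies
\[
\Cov_\pi(f,|k|)\le\tau\sum_{i\in V}\Dir_i(f).
\]
\end{definition}

The Glauber dynamics picks a uniformly random vertex $i$ and resamples $k_i$ from its conditional law under $\pi$. The next two lemmas are routine given \cite{FGZ26}, and we defer their proofs to Section~\ref{sec:missing}.

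\begin{lemma}\label{lem:mixing}
Suppose that $W$ is log-supermodular and $\pi$ has monotone Poincar\'e constant $\tau$. From any start, the Glauber dynamics is within total variation distance $\epsilon$ of $\pi$ after $\lceil n\tau\log(nK/\epsilon)\rceil$ steps.
\end{lemma}

\begin{lemma}\label{lem:algorithm}
Suppose that for every $B$ there is a partition into $K=\mathrm{poly}(B)$ cells such that, for all couplings of total at most $B$:
\begin{enumerate}
\item $W$ is log-supermodular;
\item $\pi$ has monotone Poincar\'e constant $\mathrm{poly}(n,B)$;
\item there is an FPRAS for $W(k)$, given $k$.
\end{enumerate}
Then \Spin{\rho} has an FPRAS, and $\pi$ can be sampled within distance $\epsilon$ in time $\mathrm{poly}(n,B,1/\epsilon)$.
\end{lemma}

\section{Approximation for Continuous Spins}\label{sec:ON}

We prove the following induction step.

\begin{theorem}\label{thm:step}
Let $N=a+b$ with $a,b\ge1$. Suppose that $(\mathrm G_a)$ and $(\mathrm G_b)$ hold, and that the $O(a)$ and $O(b)$ models have an FPRAS and a sampler as in Theorem~\ref{thm:ON}. Then so does the $O(N)$ model.
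\end{theorem}

Theorem~\ref{thm:ON} follows. The case $N=1$ is \cite{JS93}, with the sampler of \cite{RW99}. Then apply Theorem~\ref{thm:step} to $2=1+1$, $3=1+2$ and $4=2+2$.

\subsection{The Cells}

Write a unit vector of $\RR^a\times\RR^b$ as $(u\cos\theta,\,v\sin\theta)$, where $u,v$ are unit vectors and $\theta\in[0,\pi/2]$. Under the uniform measure, $u$, $v$ and $\theta$ are independent, and $u,v$ are uniform. The law $\nu$ of $\theta$ has density proportional to $\cos^{a-1}\theta\,\sin^{b-1}\theta$.

Once the angles $\theta=(\theta_i)_{i\in V}$ are fixed, $H$ is the sum of an $O(a)$ energy in $u$ and an $O(b)$ energy in $v$. So the angles have density proportional to
\[
A(\theta)=Z_a(J^{\cos\theta})\,Z_b(J^{\sin\theta})
\]
with respect to $\nu^{\otimes V}$. Each $\partial s_i/\partial\theta_i$ is a unit vector, so
\begin{equation}\label{eqn:lipschitz}
|\partial_i\log A|\le\sum_jJ_{ij}.
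\end{equation}

Let $K=\lceil\pi B\rceil$ and $\delta=\pi/(2K)$, so that $2B\delta\le1$. Let $I_j=[(j-1)\delta,j\delta)$, with the last interval closed. The cell $C_j$ consists of the spins whose angle lies in $I_j$. Thus
\[
W(k)=\int_{\prod_iI_{k_i}}A\,d\nu^{\otimes V}.
\]
We write $e_i$ for the $i$th unit vector of $\RR^V$.

\begin{lemma}\label{lem:cells}
Under the hypotheses of Theorem~\ref{thm:step}:
\begin{enumerate}
\item $W$ is log-supermodular;
\item $\Lambda^{-1}\le W(k+e_i)/W(k)\le\Lambda$ whenever $k_i<K$, where $\Lambda=4^Ne$;
\item there is an FPRAS for $W(k)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Lemma~\ref{lem:lsm}, both factors of $A$ are log-supermodular in $\theta$. For the first factor, note that reversing the order of all coordinates preserves log-supermodularity. Now apply Proposition~\ref{prop:KR}(1) to $A$ multiplied by the indicators of the boxes of $k$, $k'$, $k\vee k'$ and $k\wedge k'$.

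(2) Let $\theta\in I_{j+1}$, and let $\theta'$ lie in the upper half of $I_j$. Then $\theta'\le\theta\le4\theta'$, so $\cos\theta\le\cos\theta'$ and $\sin\theta\le4\sin\theta'$. Hence $\nu(I_{j+1})\le2\cdot4^{b-1}\nu(I_j)\le4^N\nu(I_j)$. By symmetry, $\nu(I_j)\le4^N\nu(I_{j+1})$. By \eqref{eqn:lipschitz}, moving one angle within $I_j\cup I_{j+1}$ changes $A$ by a factor of at most $e^{2B\delta}\le e$.

(3) By \eqref{eqn:lipschitz}, $A$ varies by a factor of at most $e^{2B\delta}\le e$ over the whole box $\prod_iI_{k_i}$. Draw $O(\epsilon^{-2})$ points from $\nu^{\otimes V}$ conditioned on this box. Estimate $A$ at each of them with the schemes for $Z_a$ and $Z_b$. Multiply the average by $\prod_i\nu(I_{k_i})$.
\end{proof}

\subsection{The Poincar\'e Inequality from Symmetry}

The next lemma is the heart of the proof. A global rotation erases all information about the cell of any one vertex. It can be carried out in small single-vertex moves, and every intermediate configuration is nearly Gibbs distributed.

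\begin{lemma}\label{lem:symmetry}
The measure $\pi$ has monotone Poincar\'e constant $4e(1+\Lambda)nK^2$.
\end{lemma}
\begin{proof}
Let $f$ be increasing. We regard $f$ and $k_i$ as functions of $s$, and draw $s$ from the Gibbs measure $\mu$. For $R\in SO(N)$, let $Rs$ be the configuration with every spin rotated by $R$. Then $Rs$ also has law $\mu$.

\emph{Step 1: a random rotation.}
Let $R$ be Haar distributed and independent of $s$, and put $s'=Rs$. Then $R$ and $s'$ are independent. Since $N\ge2$, the spin $s_i=R^{-1}s'_i$ is uniform conditionally on $s'$. So $k_i(s)$ and $f(Rs)$ are independent, and
\begin{equation}\label{eqn:haar}
\Cov(f,k_i)=\EE\big[k_i(s)\,(f(s)-f(Rs))\big]\le K\,\EE|f(s)-f(Rs)|.
\end{equation}

\emph{Step 2: small rotations.}
Fix $R$. It rotates mutually orthogonal planes by angles in $[-\pi,\pi]$. Dividing these angles by $2K$ gives a rotation $Q$ with $Q^{2K}=R$. This $Q$ moves every unit vector by geodesic distance at most $\delta$. As $\mu$ is invariant under $Q$,
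\begin{equation}\label{eqn:root}
\EE|f(s)-f(Rs)|\le2K\,\EE|f(s)-f(Qs)|.
\end{equation}

\emph{Step 3: one vertex at a time.}
Number the vertices $1,\dots,n$. Let $T_j$ apply $Q$ to the first $j$ spins only. It preserves $\rho^{\otimes V}$. It changes only the terms of $H$ that join a rotated spin to an unrotated one, so $|H(T_js)-H(s)|\le B\delta\le1$. Therefore
\begin{equation}\label{eqn:hybrid}
\EE F(T_js)\le e\,\EE F(s)\qquad\text{for every }F\ge0.
\end{equation}
The angle of a spin is its geodesic distance from the subsphere $\{\theta=0\}$. So $Q$ changes the angle by at most $\delta$, and the cell index by at most one. Put
\[
D_jf(k)=f(k+e_j)-f(k-e_j),
\]
where an argument that is out of range is replaced by $k$. Since $f$ is increasing,
\[
|f(T_js)-f(T_{j-1}s)|\le (D_jf)(T_{j-1}s).
\]
Summing over $j$ and using \eqref{eqn:hybrid},
\begin{equation}\label{eqn:gradient}
\EE|f(s)-f(Qs)|\le e\sum_j\EE_\pi D_jf.
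\end{equation}

\emph{Step 4: gradients and $\Dir_j$.}
Condition on all cell indices except $k_j$. Let $p_l$ be the conditional probability that $k_j=l$. Let $d_l\ge0$ be the increase in $f$ when $k_j$ goes from $l$ to $l+1$. The conditional mean of $D_jf$ is $\sum_{l<K}d_l(p_l+p_{l+1})$. The conditional covariance of $f$ and $k_j$ is $\sum_{l<K}d_l\Cov(\mathbf 1[k_j>l],k_j)$. By Lemma~\ref{lem:cells}(2),
\[
\Cov(\mathbf 1[k_j>l],k_j)\ge\Pr(k_j\le l)\Pr(k_j>l)\ge\tfrac12\min\{p_l,p_{l+1}\}\ge\frac{p_l+p_{l+1}}{2(1+\Lambda)}.
\]
Hence $\EE_\pi D_jf\le2(1+\Lambda)\Dir_j(f)$.

Combining this with \eqref{eqn:haar}, \eqref{eqn:root} and \eqref{eqn:gradient} gives
\[
\Cov(f,k_i)\le4e(1+\Lambda)K^2\sum_j\Dir_j(f).
\]
Summing over $i$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:step}]
Lemmas~\ref{lem:cells} and~\ref{lem:symmetry} verify the hypotheses of Lemma~\ref{lem:algorithm}. This gives the FPRAS and a sampler for $k$.

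Given $k$, draw $\theta$ by rejection sampling from $\nu^{\otimes V}$ conditioned on the box of $k$, using estimates of $A$. The acceptance probability is bounded below by a constant, since $A$ varies by a factor of at most $e$ on the box. Given $\theta$, the configurations $u$ and $v$ are independent. They follow the $O(a)$ and $O(b)$ Gibbs measures with couplings $J^{\cos\theta}$ and $J^{\sin\theta}$, which we can sample by hypothesis.
\end{proof}

\subsection{Discussion of the \texorpdfstring{$N\ge5$}{N>=5} Case}\label{sec:discussion}

Lemma~\ref{lem:symmetry} holds in every dimension. The restriction $N\le4$ enters only through $(\mathrm G_a)$ and $(\mathrm G_b)$. As far as we know, the second inequality in $(\mathrm G_a)$ is open for $a\ge3$. If $(\mathrm G_a)$ holds for all $a\le\lceil N/2\rceil$, then Theorem~\ref{thm:step} and induction give an FPRAS for the $O(N)$ model.

\section{Approximation beyond the Lee--Yang Regime}\label{sec:BC}

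We now prove the algorithmic half of Theorem~\ref{thm:BC}, so let $\kappa\ge1/3$. Use the two cells $\{0\}$ and $\{\pm1\}$, and record them by $r_i=s_i^2\in\{0,1\}$. The cell weight is
\[
W(r)=\kappa^{|r|}(1-\kappa)^{n-|r|}Z_1(J^r).
\]
It is log-supermodular by Lemma~\ref{lem:lsm}, and has an FPRAS by \cite{JS93}. By Lemma~\ref{lem:algorithm}, it remains to prove the following.

\begin{lemma}\label{lem:BCpoincare}
If $\kappa\ge1/3$, then $\pi$ has monotone Poincar\'e constant $3n(1+B)$.
\end{lemma}

\subsection{The Walk Expansion}

Let $\rho_0=\rho$. For $l\ge1$, let $\rho_l$ be the probability measure on $[-1,1]$ with density proportional to $(1-s^2)^{l-1}$. Their second moments are $m_0=\kappa$ and $m_l=1/(2l+1)$. For smooth $F$,
\begin{equation}\label{eqn:parts}
\int sF(s)\,d\rho_l=m_l\int F'(s)\,d\rho_{l+1}.
\end{equation}
For $l=0$ this is the fundamental theorem of calculus, and for $l\ge1$ it is integration by parts.

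For a vector $\alpha$ of non-negative integers indexed by $V$, put
\[
[G]_\alpha=\int G\,e^H\prod_i\rho_{\alpha_i}(ds_i),\qquad\av{G}_\alpha=[G]_\alpha/[1]_\alpha.
\]
In these expressions, $r_i$ means $s_i^2$ if $\alpha_i=0$, and means $1$ if $\alpha_i\ge1$. Let $g$ be a function of $r$. Whenever $s_x\ne0$ we have $r_x=1$. So \eqref{eqn:parts}, applied at $x$, gives
\[
[g\,s_xs_y]_\alpha=m_{\alpha_x}\Big(\mathbf 1[x=y]\,[g]_{\alpha+e_x}+\sum_zJ_{xz}\,[g\,s_zs_y]_{\alpha+e_x}\Big).
\]

We iterate this identity. For a walk $\omega=(\omega_0,\dots,\omega_\ell)$, let $\alpha(\omega)=\sum_je_{\omega_j}$ count its visits, and put
\[
c_\alpha(\omega)=\prod_{j=1}^{\ell}J_{\omega_{j-1}\omega_j}\ \prod_{i\in V}\ \prod_{l=\alpha_i}^{\alpha_i+\alpha(\omega)_i-1}m_l.
\]
Then
\begin{equation}\label{eqn:walk}
[g\,s_xs_y]_\alpha=\sum_{\omega:x\to y}c_\alpha(\omega)\,[g]_{\alpha+\alpha(\omega)}.
\end{equation}
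Indeed, after $\ell$ iterations some vertex has been visited at least $\ell/n$ times. So the remainder is at most $\|g\|_\infty e^BB^\ell/\lfloor\ell/n\rfloor!$, which tends to zero faster than any exponential. The same bound gives absolute convergence.

\subsection{The Effect of One Visit}

A visit to $z$ sets $r_z$ to $1$. The next lemma says that it can only lower the other magnitudes. This is where the threshold $1/3$ comes from.

\begin{lemma}\label{lem:visit}
Let $\kappa\ge1/3$, let $f$ be increasing, and put $g_z(r)=f(r\vee e_z)-f(r)\ge0$. Then for all $\alpha$ and $z$,
\[
\av{f}_{\alpha+e_z}-\av{f}_\alpha\le\av{g_z}_\alpha.
\]
\end{lemma}
\begin{proof}
Under $\av{\cdot}_\alpha$, the magnitudes $t_i=|s_i|$ have density proportional to $Z_1(J^t)$ with respect to a product measure. This density is log-supermodular.

If $\alpha_z\ge1$, then passing to $\alpha+e_z$ reweights the measure by the decreasing function $1-t_z^2$. The FKG inequality gives $\av{f}_{\alpha+e_z}\le\av{f}_\alpha$.

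Now let $\alpha_z=0$. We first check \eqref{eqn:wells} for $\nu=\rho_0$ and $\nu'=\rho_1$. The integral vanishes if $p+q$ is odd, and is non-negative if $p$ and $q$ are both even. If both are odd, it equals
\[
\frac\kappa2\int_{-1}^1(1+y)^p(1-y)^q\,dy-\frac{1-\kappa}{p+q+1}
=\frac{\kappa\,2^{p+q}/\binom{p+q}{p}-(1-\kappa)}{p+q+1}\ge\frac{3\kappa-1}{p+q+1}\ge0.
\]

For $t\in[0,1]^{V\setminus\{z\}}$, let $A(t)$ and $A'(t)$ be the integrals of $Z_1(J^{(t,|s_z|)})$ against $\rho_0(ds_z)$ and $\rho_1(ds_z)$. Up to normalization, these are the densities of $(t_i)_{i\ne z}$ under $\alpha$ and $\alpha+e_z$, with respect to the same product measure. By Proposition~\ref{prop:KR}, $A$ is log-supermodular.

The derivative $\partial_i\log A$ is a non-negative combination of two-point functions, in a ferromagnet whose spins other than $z$ are Ising spins. The derivative $\partial_i\log A'$ is the same combination with $\rho_1$ in place of $\rho_0$. By Proposition~\ref{prop:wells}, $A'/A$ is therefore decreasing. Since $f(r\vee e_z)$ is an increasing function of $t$, the FKG inequality gives $\av{f}_{\alpha+e_z}\le\av{f(r\vee e_z)}_\alpha$.
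\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:BCpoincare}]
Fix an increasing $f$ and a vertex $v$. Let $p(\omega)=c_0(\omega)[1]_{\alpha(\omega)}/[1]_0$. Since $r_v=s_vs_v$, the expansion \eqref{eqn:walk} gives $\sum_{\omega:v\to v}p(\omega)=\av{r_v}_0\le1$ and
\[
\Cov(f,r_v)=\sum_{\omega:v\to v}p(\omega)\big(\av{f}_{\alpha(\omega)}-\av{f}_0\big).
\]
Telescope along $\omega$ and apply Lemma~\ref{lem:visit} to each visit. The first visit contributes at most $\av{g_v}_0$ in total.

Every later visit is specified by the preceding part $\omega':v\to x$ of the walk and the visited vertex $z$. By \eqref{eqn:walk} with $g=1$, the walks that begin with $\omega'$ and then $z$ have total weight
\[
c_0(\omega')\,J_{xz}\,[s_zs_v]_{\alpha(\omega')}/[1]_0\le p(\omega')J_{xz}.
\]
Using \eqref{eqn:walk} once more, the later visits contribute at most
\[
\sum_{x,z}J_{xz}\sum_{\omega':v\to x}p(\omega')\av{g_z}_{\alpha(\omega')}
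=\sum_{x,z}J_{xz}\av{g_z\,s_vs_x}_0\le B\sum_z\av{g_z}_0.
\]
So $\Cov(f,r_v)\le(1+B)\sum_z\av{g_z}_0$.

Let $\pi_z$ be the conditional probability that $r_z=1$ given the other magnitudes. Let $\nabla_zf$ be the increase in $f$ when $r_z$ goes from $0$ to $1$. Since $Z_1(J^r)$ is increasing in $r$, we have $\pi_z\ge\kappa\ge1/3$. Thus
\[
\av{g_z}_0=\EE[(1-\pi_z)\nabla_zf]\le3\,\EE[\pi_z(1-\pi_z)\nabla_zf]=3\,\Dir_z(f).
\]
Summing over $v$ finishes the proof.
\end{proof}

\section{Hardness below the Threshold}\label{sec:hardness}

We prove the other half of Theorem~\ref{thm:BC}, so let $\kappa<1/3$. Constants in this section may depend on $\kappa$. The gadget is a clique at its first-order phase transition.

\subsection{The Gadget}

Let $\psi(h)=\log(1-\kappa+\kappa\cosh h)$, and let $I$ be its Legendre transform on $[-1,1]$. Put
\[
\beta_c=\inf_{0<m\le1}2I(m)/m^2,\qquad\Phi(m)=I(m)-\beta_cm^2/2\ge0.
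\]
We have $\psi(h)=\kappa h^2/2+\kappa(1-3\kappa)h^4/24+O(h^6)$. So $2I(m)/m^2$ tends to $1/\kappa$ as $m\to0$, and is smaller than $1/\kappa$ for small $m>0$. Also $I'(m)\to\infty$ as $m\to1$. Hence the infimum is attained at some $m_*\in(0,1)$.

This $m_*$ is the only positive zero of $\Phi$. Indeed, two positive zeros would give four critical points of $\Phi$ in $(0,1)$, and so four positive solutions of $h=\beta_c\psi'(h)$. Rolle's theorem rules this out, because
\[
\psi'''(h)=\frac{\kappa\sinh h\,\big((1-\kappa)^2-2\kappa^2-\kappa(1-\kappa)\cosh h\big)}{(1-\kappa+\kappa\cosh h)^3}
\]
has only one positive zero. Since $\Phi$ is analytic on $(-1,1)$, there are $c>0$ and $p\ge2$ with
\[
\Phi(m)\ge c\,\operatorname{dist}(m,\{0,\pm m_*\})^p.
\]

Take a clique on $M$ vertices with all couplings $\beta/M$, where $|\beta-\beta_c|\le M^{-3/4}$. If its average spin is $m$, then $H=\beta Mm^2/2+O(1)$. Let $\eta=M^{-1/(2p)}$. For $t\in\{-1,0,1\}$, say that the clique is in \emph{phase $t$} if $|m-tm_*|\le\eta$. Let $w_t$ be the contribution of phase $t$ to its partition function, so that $w_1=w_{-1}$. Let $w_{\mathrm{out}}$ be the remaining contribution.

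By Chernoff's bound, the average spin equals $m$ with a priori probability at most $e^{-MI(m)}$. By Stirling's formula, this is attained up to a factor $M^{O(1)}$ at some point within $O(1/M)$ of $tm_*$. Therefore
\begin{equation}\label{eqn:phases}
\log w_t=(\beta-\beta_c)Mt^2m_*^2/2+o(M^{1/4}),\qquad\log w_{\mathrm{out}}\le-cM^{1/2}+O(M^{1/4}).
\end{equation}
Each $w_t$ is a sum of $O(M^2)$ explicit terms, and $\log(w_1/w_0)$ is $O(M)$-Lipschitz in $\beta$. So for large $M$ and any target $a$ with $|a|\le M^{1/5}$, a grid search finds a $\beta$ with $|\log(w_1/w_0)-a|\le1/M$. The constants $\beta_c$ and $m_*$ can likewise be found to inverse polynomial precision by grid search.

\subsection{The Reduction}

Counting the downsets of a partial order is equivalent to \BIS\ under approximation-preserving reductions \cite{DGGJ04}. So let $D$ be an acyclic digraph on $n$ vertices. Let $X\ge1$ be the number of $t\in\{0,1\}^n$ with $t_u\le t_v$ for every arc $(u,v)$. Put $L=n\log3+\log(100/\epsilon)$.

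Take one clique for each vertex $u$ of $D$, with target $a_u=-L(1+\operatorname{outdeg}(u))$. Take one more clique, indexed by $0$, with target $a_0=L$. Link clique $0$ to every other clique, and link cliques $u$ and $v$ for each arc $(u,v)$. A link joins all pairs of vertices across the two cliques, with coupling $L/(m_*M)^2$. If the two cliques are in phases $t_u$ and $t_v$, the link contributes $L(t_ut_v+O(\eta))$ to $H$.

Let $M$ be a sufficiently large polynomial in $n$ and $1/\epsilon$. The links change $H$ by $O(Ln^2)$ in total. So by \eqref{eqn:phases}, configurations in which some clique has no phase are negligible. Up to a factor $1\pm\epsilon/10$, the partition function divided by the product of the $w_0$'s is then
\[
\sum_{t\in\{-1,0,1\}^{n+1}}\exp\Big(L|t_0|+L\sum_{u\ne0}(t_0t_u-|t_u|)+L\sum_{(u,v)\in D}(t_ut_v-|t_u|)\Big).
\]
If $t_0=1$, the exponent is $L$ when the other coordinates form one of the $X$ solutions, and is at most $0$ otherwise. The case $t_0=-1$ is symmetric. If $t_0=0$, the exponent is at most $0$. So the sum lies between $2e^LX$ and $2e^LX+3^{n+1}$, which is at most $2e^LX(1+\epsilon/10)$.

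The instance has polynomial size and polynomial total coupling, so this is an approximation-preserving reduction. This completes the proof of Theorem~\ref{thm:BC}. \qed

\section{Missing Proofs}\label{sec:missing}

\subsection{Details about the Monotone Poincar\'e Inequality}

\begin{proof}[Proof of Lemma~\ref{lem:mixing}]
Let $P$ be the transition matrix. By log-supermodularity, the conditional law of $k_i$ is stochastically increasing in the other coordinates. So copies of the chain can be coupled to preserve their order, and $P$ maps increasing functions to increasing functions.

Let $\top$ be the largest state, and let $h_t=P^t(\top,\cdot)/\pi(\cdot)$. By reversibility, $h_t=P^t(\cdot,\top)/\pi(\top)$. Hence $h_t$ is increasing and $h_{t+1}=Ph_t$. The expected value of $|k|$ at time $t$ exceeds its stationary value by $d_t=\Cov_\pi(h_t,|k|)$. We have
\[
d_t-d_{t+1}=\EE_\pi\big[|k|\,(I-P)h_t\big]=\frac1n\sum_i\Dir_i(h_t)\ge\frac{d_t}{n\tau}.
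\]
So $d_t\le d_0e^{-t/(n\tau)}$. The same argument, applied to minus the density, bounds the deficit of the chain started from the smallest state.

The initial excess and deficit sum to at most $nK$. Under the monotone coupling, the two extreme chains therefore differ at time $t$ with probability at most $nKe^{-t/(n\tau)}$. All other copies, including a stationary one, lie between them.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:algorithm}]
Let $T$ be the number of steps in Lemma~\ref{lem:mixing} for error $\eta$. One step needs $K$ cell weights. Estimate each to relative error $\eta/T$ with failure probability $\eta/(KT)$, by taking medians of independent runs. The simulated step is then within distance $O(\eta/T)$ of the true one. So we can sample $\pi$ within distance $O(\eta)$ in time $\mathrm{poly}(n,B,1/\eta)$.

Let $L=\lceil B\rceil$. For $0\le l\le L$, let $W_l$ and $\pi_l$ correspond to the couplings $lJ/L$, with the same cells. Since $Z_\rho(0)=1$,
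\[
Z_\rho(J)=\prod_{l=0}^{L-1}\EE_{\pi_l}\big[W_{l+1}(k)/W_l(k)\big].
\]
Each ratio lies in $[1/e,e]$, because $|H|\le L$, and it can be estimated by hypothesis (3). By Hoeffding's inequality, $O(L^2\epsilon^{-2}\log(2L))$ samples give a factor to relative error $\epsilon/(4L)$ with failure probability at most $1/(8L)$. Taking $\eta$ and the errors in the ratios to be small inverse polynomials completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:wells}}

Let $s$ and $s'$ be configurations of the two systems, and put $x=s+s'$ and $y=s-s'$. Up to a positive factor, the difference of the two correlations is the integral of $(s_is_j-s_i's_j')\,e^{H(s)+H(s')}$ against the product of the spin measures. We have
\[
s_is_j+s'_is'_j=\tfrac12(x_ix_j+y_iy_j),\qquad s_is_j-s'_is'_j=\tfrac12(x_iy_j+y_ix_j).
\]
Expanding the exponential therefore gives a non-negative combination of products of single-vertex integrals of $x^py^q$. At the special vertex these are non-negative by \eqref{eqn:wells}. At an Ising vertex $xy=0$, and odd moments vanish, so they are non-negative there too. \qed

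\end{document}
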